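\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\E}{E^\eta_N}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Cap}{\operatorname{Cap}}

\title[Planar random-field Discrete Gaussian model]{Invisibility of the integers and scaling limit for the planar random-field Discrete Gaussian model}
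\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Discrete Gaussian model on $\Z^2$ in an i.i.d.\ external field of finite variance. Dario, Harel and Peled~\cite{DHP23} showed that its height in a box of size $N$ is of order $N$. We identify its scaling limit. At every temperature and every disorder strength, the interface stays within distance $N^{1-\kappa}$ of the real-valued ground state for some $\kappa>0$, and so converges to the continuum membrane field with no renormalisation of the stiffness. The same limit holds for every bounded, possibly non-convex, perturbation of the quadratic potential. For a Gaussian field of small strength $\lambda$, we show that the ground state stops feeling the integers at the length $\exp(\lambda^{-2+o(1)})$. The proof starts from the block-shift comparison used by Chalhoub, Dario, Faipeur and Le Ny~\cite{CDFL26} for one-dimensional chains. This comparison is exactly critical in the plane, and we improve it by a multiscale coupling of the disorder.
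\end{abstract}
\maketitle

\section{Introduction}

\subsection{Models and motivations}

The \emph{Discrete Gaussian model} describes a crystal surface by placing an integer height at each site of $\Z^d$ and charging each edge the square of its height difference. In the plane, the restriction to integer heights is felt at all scales. It makes the surface flat at low temperature. At high temperature the surface is rough~\cite{FS81} and converges to a Gaussian free field~\cite{BPR24}, but the temperature of the limit differs from that of the model~\cite{GS23}.

We are interested in what happens when a quenched random field is added, so that the formal Hamiltonian becomes
\[
H(\phi)=\frac12\sum_{x\sim y}(\phi(x)-\phi(y))^2-\lambda\sum_x\eta_x\phi(x).
\]
Over real heights, the minimiser solves the Poisson equation $-\Delta u=\lambda\eta$. In a box of size $N$ it is of order $N^{(4-d)/2}$ when $d\le 3$. Borrowing a phrase of Garban~\cite{Gar23}, we say that the integers are \emph{invisible} if the integer-valued surface agrees with $u$ to leading order.

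The integers are always invisible for $d=1$~\cite{CDFL26}. They are visible for $d=3,4$ at low temperature and weak disorder, where they localise the surface~\cite{DHP23}. In the physical dimension $d=2$, only the order of magnitude of the height was known: by~\cite[Theorem 4]{DHP23}, its mean square lies between $ce^{-1/(c\lambda^2)}N^2$ and $C(1+\lambda^2+\beta^{-1})N^2$. The authors of that work expected the integer- and real-valued models to behave differently at weak disorder.

This article settles the two-dimensional case. The integers are invisible for all values of the parameters, and the limit is the membrane field. The difference anticipated in~\cite{DHP23} does occur, but only below a crossover length, which we determine.

\subsection{Framework and results}

\subsubsection{Height functions}
For $N\ge2$, let $\Lambda_N:=\{-N,\dots,N\}^2$. We write $\Omega_N^\R$ for the space of functions $\Z^2\to\R$ which vanish outside $\Lambda_N$, and $\Omega_N$ for its integer-valued elements. Edges are oriented in the positive coordinate directions, and $\nabla f(e):=f(y)-f(x)$ for $e=(x,y)$. Sums over $e$ run over the edges with an endpoint in $\Lambda_N$.

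\subsubsection{Hamiltonian and random field}
The disorder is an i.i.d.\ family $\eta=(\eta_x)_{x\in\Z^2}$ with mean $0$ and variance $1$, whose law and expectation are denoted by $\bbP$ and $\bbE$. No other assumption is made, and the law may be discrete. For $\lambda>0$, set
\[
\mathcal H^\eta_N(\phi):=\frac12\sum_e\nabla\phi(e)^2-\lambda\sum_{x\in\Lambda_N}\eta_x\phi(x).
\]
The minimiser of $\mathcal H_N^\eta$ over $\Omega_N^\R$ is the \emph{real-valued ground state}
\[
u^\eta:=\lambda G\eta,
\]
where $G$ is the inverse of the Dirichlet Laplacian of $\Lambda_N$ (see Section~\ref{sec:green}).

\subsubsection{Disordered Gibbs measures}

\begin{definition}[Random-field Discrete Gaussian model]
For $\beta\in(0,\infty)$, let $\mu^\eta_N$ be the probability measure on $\Omega_N$ proportional to $\exp(-\beta\mathcal H^\eta_N)$. For $\beta=\infty$, it is the uniform measure on the minimisers of $\mathcal H_N^\eta$ in $\Omega_N$. Its expectation is denoted by $\E$.
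\end{definition}

Our argument applies to the following larger class.

\begin{definition}[Perturbed models]\label{def:pert}
Let $K\ge0$. For each edge $e$, let $U_e:\R\to[-K,K]$ be measurable. For each site $x$, let $\pi_x$ be a non-zero locally finite measure on $\R$ which is invariant under integer translations. For $\beta\in(0,\infty)$, the associated \emph{perturbed model} is the probability measure on $\Omega_N^\R$
\[
\mu^\eta_N(d\phi)\propto\exp\Big(-\beta\mathcal H_N^\eta(\phi)-\beta\sum_eU_e(\nabla\phi(e))\Big)\prod_{x\in\Lambda_N}\pi_x(d\phi(x)).
\]
We call it \emph{periodic} if every $U_e$ is $1$-periodic.
\end{definition}

The Discrete Gaussian model is the periodic model with $U_e=0$ and $\pi_x$ the counting measure on $\Z$. The class also contains the sine-Gordon model, surfaces on a disordered substrate, and real-valued surfaces with the non-convex potentials of Biskup and Koteck\'y~\cite{BK07}.

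\subsubsection{Results}
The rates below involve the two numbers
\[
m:=\min_{a\in\R}\bbE|\eta_0-a|\in(0,1]\qquad\text{and}\qquad\gamma:=\min(1,\lambda m)^2 .
\]

\begin{theorem}[Invisibility of the integers]\label{thm:main}
There is a universal constant $c>0$ with the following property. For all $\beta_0,\lambda_0>0$ there is $C:=C(\beta_0,\lambda_0)<\infty$ such that, for all $\beta\in[\beta_0,\infty]$, $\lambda\in(0,\lambda_0]$ and $N\ge2$, the random-field Discrete Gaussian model satisfies
\begin{align}
\max_{x\in\Lambda_N}\bbE\,\E\big[(\phi(x)-u^\eta(x))^2\big]&\le CN^{2-c\gamma},\label{eq:main1}\\
\bbE\,\E\Big[\max_{x\in\Lambda_N}|\phi(x)-u^\eta(x)|\Big]&\le CN^{1-c\gamma}\ln N.\label{eq:main2}
\end{align}
\end{theorem}

\begin{theorem}[Universality]\label{thm:univ}
Every perturbed model with $\beta\in[\beta_0,\infty)$ and $\lambda\in(0,\lambda_0]$ satisfies
\[
\max_{x\in\Lambda_N}\bbE\,\E\big[(\phi(x)-u^\eta(x))^2\big]\le\frac{CN^2}{(1+\gamma\ln N)^{1/25}},
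\]
with $C:=C(\beta_0,\lambda_0,K)<\infty$. If the model is periodic, then \eqref{eq:main1} and \eqref{eq:main2} hold as well.
\end{theorem}

Since $u^\eta$ is of order $\lambda N$, these estimates determine the scaling limit.

\begin{definition}[Membrane field]
Let $(X_k)_{k\in\{1,2,\dots\}^2}$ be i.i.d.\ standard Gaussian variables. The membrane field on $(-1,1)^2$ with Navier boundary condition is
\[
\mathfrak h(z):=\sum_k\frac{4X_k}{\pi^2|k|^2}\prod_{i=1}^2\sin\Big(\frac{\pi k_i(z_i+1)}2\Big).
\]
It solves the Dirichlet problem for $-\Delta$ with a white noise on the right-hand side.
\end{definition}

\begin{theorem}[Scaling limit]\label{thm:limit}
Fix $\lambda>0$. Consider the Discrete Gaussian model with $\beta\in(0,\infty]$, or perturbed models with fixed $\beta$ and $K$. Under the annealed law $\bbP(d\eta)\mu_N^\eta(d\phi)$,
\[
\big(N^{-1}\phi(\lfloor Nz\rfloor)\big)_{z\in(-1,1)^2}\underset{N\to\infty}{\overset{\mathcal L}{\longrightarrow}}\lambda\mathfrak h,
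\]
both in $\mathbb L^2((-1,1)^2)$ and in the sense of finite-dimensional distributions. Moreover,
\[
\frac1{N^2}\,\bbE\,\E[\phi(0)^2]\underset{N\to\infty}{\longrightarrow}\lambda^2v_*,\qquad v_*:=\frac{16}{\pi^4}\sum_{k_1,k_2\ge1\text{ odd}}\frac1{|k|^4}\approx0.046 .
\]
\end{theorem}

The last result locates the length at which the integers disappear.

\begin{theorem}[Crossover length at weak disorder]\label{thm:weak}
Consider the Discrete Gaussian model with standard Gaussian disorder and $\beta=\infty$. There are universal constants $c,C>0$ such that, for $\lambda\le c$ and $N\ge2$:
\begin{enumerate}
\item if $\ln N\ge C\lambda^{-2}\ln(1/\lambda)$, then $\bbE\,\E\|\phi-u^\eta\|_2^2\le\lambda\,\bbE\|u^\eta\|_2^2$;
\item if $\ln N\le c\lambda^{-2}/\ln(1/\lambda)$, then $\bbE\,\E\|\phi\|_2^2\le\lambda\,\bbE\|u^\eta\|_2^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
We add some comments on these statements.
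\begin{itemize}
\item By the second part of Theorem~\ref{thm:weak}, the order $\lambda^2$ of the exponent in \eqref{eq:main1} is optimal as $\lambda\to0$, up to a factor $\ln^2(1/\lambda)$.
\item The crossover length is much larger than the length $\exp(\lambda^{-4/3})$ which governs the planar random-field Ising model~\cite{DW23}.
\item The constants depend on $(U_e)$ and $(\pi_x)$ only through $K$. These objects may therefore be random, provided that they are independent of $\eta$.
\item We make no claim about potentials at unbounded distance from a parabola, nor about $d\ge3$.
\end{itemize}
\end{remark}

Table~\ref{tab} compares the nearest-neighbour models across dimensions.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
$\bbE\,\E[\phi(0)^2]$&$\Z$-valued&$\R$-valued&Reference\\\hline
$d=1$, all $\beta,\lambda$&$\sim\lambda^2N^3/6$&$\sim\lambda^2N^3/6$&\cite{CDFL26}\\\hline
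$d=2$, all $\beta,\lambda$&$\sim v_*\lambda^2N^2$&$\sim v_*\lambda^2N^2$&Theorem~\ref{thm:limit}\\\hline
$d=3$, $\beta\gg1$, $\lambda\ll1$&bounded&$\asymp N$&\cite{DHP23}\\\hline
$d=4$, $\beta\gg1$, $\lambda\ll1$&bounded&$\asymp\ln N$&\cite{DHP23}\\\hline
\end{tabular}
\caption{Height at the origin. The last two rows assume Gaussian disorder.}\label{tab}
\end{table}

\subsection{Related works}

\emph{Interfaces in a random field.}
The Imry--Ma phenomenon~\cite{IM75,AW90} has a counterpart for real-valued gradient interfaces. In the plane, a random field rules out covariant gradient Gibbs measures with integrable force~\cite{EK08} and defeats arbitrarily strong pinning~\cite{KO08}. Gibbs measures in higher dimensions are studied in~\cite{CK12,CK15,Dar23}. The order of the height for uniformly convex potentials was found in~\cite{DHP23}, where the membrane field is proposed as their scaling limit (see also~\cite[Section 1.1]{Dar23}). For the quadratic real-valued model, the convergence is a linear computation (see~\cite{CHR18} for the torus).

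\medskip
\emph{Invisibility of the integers.}
The phenomenon was established in~\cite{Gar23} for long-range chains without disorder at high temperature. The work closest to ours is~\cite{CDFL26}, which proves it for chains in a random field. From it we take the strategy of comparing the interface with $u^\eta$, and the tool used for this purpose: shifting the heights by an integer on a block. The integer-valued membrane model of~\cite{CDH26} is a different object, whose fluctuations are thermal.

\medskip
\emph{Non-convex potentials.}
Without a field, non-convex potentials can produce phase coexistence~\cite{BK07}. Their scaling limits have been obtained under structural assumptions, see for instance~\cite{BS11,BCS26}. Theorem~\ref{thm:univ} needs no regularity, symmetry or smallness of the perturbation.

\medskip
\emph{Origin of the other tools.}
Height bounds are deduced from the stability of the energy under shifts in~\cite{DEHP24}, where the law of the environment is exactly shift-invariant. Here it is not, and Proposition~\ref{prop:stab} serves as a substitute. Rounding with a common random threshold is the device behind the Lov\'asz extension~\cite{Lov83}. Each step of our coupling is a Mineka coupling~\cite{Min73}, and their iteration over scales is inspired by Rudolph's nesting argument~\cite{Rud78} and by Alberti's Lusin theorem for gradients~\cite{Alb91}. Lemma~\ref{lem:gauss} uses a Bernoulli decomposition of the disorder, as in~\cite{AGKW09}. Finally, the logarithmic growth of the variance of $\nabla u^\eta$, which drives the proof, is also the source of the logarithm in planar optimal matching~\cite{AKT84,AGGT26}.

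\subsection{Sketch of proof}

Consider the ground state $\phi$ of the Discrete Gaussian model and set $\psi:=\phi-u^\eta$. As in~\cite{CDFL26}, comparing $\phi$ with $\phi\pm\one_B$ shows that $|\sum_{x\in B}\Delta\psi(x)|$ is at most half the number of edges leaving $B$. Applying this to the level sets of the Green's function gives
\[
|\psi(0)|\le\tfrac12\|\nabla G\delta_0\|_1\le CN .
\]
In dimension one this is negligible compared with $u^\eta(0)$. In dimension two it has the same order, and we need three further steps.

\emph{Step 1: all block shifts at once.} Let $F(u):=\min_{\phi\in\Omega_N}\frac12\|\nabla(\phi-u)\|_2^2$. Shifting simultaneously on a randomly chosen family of level sets of a function $f$ yields
\[
|F(u+f)-F(u)|\le\frac12\sum_e\dist(\nabla f(e),\Z).
\]
The point is that the cost of each edge is bounded, however large the gradient is.

\emph{Step 2: a coupling of the disorder.} Let $h$ be a smooth function with slope of order one. We couple two copies $u,u'$ of the real-valued ground state, up to negligible errors, so that $\nabla(u+h-u')$ is close to an integer on most edges. The coupling goes from large to small scales. At each scale, it changes the slope of $u+h-u'$ by a centred random amount which is at most a small multiple of that slope. Such a multiplicative martingale collapses at most points. Its mean is conserved, but is carried by a thin set, which costs little by Step~1. Together with a concentration estimate, this gives $F(u^\eta+h)-F(u^\eta)=o(N^2)$.

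\emph{Step 3: back to the heights.} The function $F$ is semiconcave and its gradient is $\Delta\psi$. Taking for $h$ a small multiple of a regularised Green's function, Step~2 shows that the local averages of $\psi$ are $o(N)$. The block shifts control the difference between $\psi$ and its local averages.

At positive temperature, $F$ is replaced by a free energy and the steps are the same.

\subsection{Convention for constants}
We fix $\beta_0$, $\lambda_0$ and $K$. Constants denoted by $C$ depend at most on these three numbers, and constants denoted by $c$ are positive and universal. Their values can change at each occurrence. Until Section~\ref{sec:limit} we work with a perturbed model, with $\beta\in[\beta_0,\infty)$ and $\lambda\le\lambda_0$.

\section{Notation and preliminary results}

\subsection{Notation}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ for the unnormalised scalar product and $\ell^p$-norms, on sites or on edges. The symbol $\nabla$ is reserved for discrete gradients, and $\partial$ denotes derivatives in the continuum. Set $K_0:=\frac12+2K$, and let
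\[
\Gamma:=\Z\ \text{ if the model is periodic},\qquad\Gamma:=\{0\}\ \text{ otherwise}.
\]
For $t\in\R$ and $f\in\Omega_N^\R$, define
\[
\omega(t):=\min(1,\dist(t,\Gamma))\qquad\text{and}\qquad\cD(f):=\sum_e\omega(\nabla f(e)).
\]
The function $\omega$ is even, subadditive and $1$-Lipschitz, and $\cD(f)\le\|\nabla f\|_1$.

\subsection{The Dirichlet Green's function}\label{sec:green}
Let $Af(x):=\sum_{y\sim x}(f(x)-f(y))$ for $x\in\Lambda_N$, so that $\langle f,Ag\rangle=\langle\nabla f,\nabla g\rangle$ on $\Omega_N^\R$, and let $G:=A^{-1}$. An orthonormal eigenbasis of $A$ and its eigenvalues are given, for $k\in\{1,\dots,2N+1\}^2$, by
\begin{equation}\label{eq:sine}
S_k(x):=\frac1{N+1}\prod_{i=1}^2\sin\Big(\frac{\pi k_i(x_i+N+1)}{2N+2}\Big),\qquad\nu_k:=\sum_{i=1}^24\sin^2\Big(\frac{\pi k_i}{4N+4}\Big)\asymp\frac{|k|^2}{N^2}.
\end{equation}
For $x\in\Lambda_N$ and $R\in[1,N]$, the Green's function regularised at scale $R$ is $g_{x,R}:=Ge^{-R^2A}\delta_x$. The next estimates are standard, and are proved in Appendix~\ref{app}.

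\begin{proposition}[Properties of the Green's function]\label{prop:green}
With a universal constant $C$:
\begin{enumerate}
\item $\|\nabla g_{x,R}\|_2^2\le C\ln(2N/R)$ and $\|Ag_{x,R}\|_2\le C/R$;
\item $\|\nabla(G\delta_x-g_{x,R})\|_1\le CR$ and $\|\nabla G\delta_x\|_1\le CN$;
\item $\sum_{y\in\Lambda_N}(\nabla G\delta_y(e))^2\le C\ln N$ for every edge $e$;
\item for $f\in\Omega_N^\R$, one has $\|f\|_2\le CN\|\nabla f\|_2$ and $\|\nabla f\|_2\le CN\|Af\|_2$, and the second differences of $f$ inside $\Lambda_N$ have $\ell^2$-norm at most $C\|Af\|_2$.
\end{enumerate}
\end{proposition}

\subsection{The free energy}
For $u\in\Omega_N^\R$, define
\[
F(u):=-\frac1\beta\ln\int\exp\Big(-\frac\beta2\|\nabla(\phi-u)\|_2^2-\beta\sum_eU_e(\nabla\phi(e))\Big)\prod_{x\in\Lambda_N}\pi_x(d\phi(x)).
\]
Let $E_u$ be the expectation under the corresponding probability measure, and write $\psi:=\phi-u$. Completing the square shows that $\E=E_{u^\eta}$. Expanding $\|\nabla(\psi-f)\|_2^2$ gives, for $f\in\Omega_N^\R$,
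\begin{equation}\label{eq:laplace}
E_u\big[e^{\beta\langle Af,\psi\rangle}\big]=\exp\Big(\beta\big(\tfrac12\|\nabla f\|_2^2+F(u)-F(u+f)\big)\Big).
\end{equation}
By Jensen's inequality, this implies
\begin{equation}\label{eq:semi}
F(u+f)\le F(u)-\langle Af,E_u[\psi]\rangle+\tfrac12\|\nabla f\|_2^2 .
\end{equation}
For $n\in\Omega_N$, the map $\phi\mapsto\phi+n$ preserves $\prod_x\pi_x$. Hence
\begin{equation}\label{eq:integer}
|F(u+n)-F(u)|\le2K\,\#\{e:\nabla n(e)\notin\Gamma\}.
\end{equation}
In particular, the left-hand side vanishes for periodic models.

\section{Block shifts}

Both lemmas of this section hold for every $u$, and hence for every realisation of the disorder. The first is the planar form of~\cite[Lemma 5.2 and Proposition 5.1]{CDFL26}. We use exponential moments in place of entropy, and level sets in place of summation by parts.

\begin{lemma}\label{lem:block}
For all $u,f\in\Omega_N^\R$ with $f\ne0$,
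\begin{equation}\label{eq:block}
E_u\Big[\exp\Big(\beta\frac{|\langle Af,\psi\rangle|}{\|\nabla f\|_1}\Big)\Big]\le2e^{\beta K_0}.
\end{equation}
In particular, $E_u[|\langle Af,\psi\rangle|^3]\le C\|\nabla f\|_1^3$.
\end{lemma}

\begin{proof}
For a non-empty set $B\subseteq\Lambda_N$, let $\Cap(B):=\|\nabla\one_B\|_1=\|\nabla\one_B\|_2^2\ge1$. By \eqref{eq:laplace} and \eqref{eq:integer},
\[
E_u\big[e^{\pm\beta\langle A\one_B,\psi\rangle}\big]\le e^{\beta K_0\Cap(B)}.
\]
Raising this to the power $1/\Cap(B)$ and using Jensen's inequality proves \eqref{eq:block} for $f=\one_B$. For a general $f$, write
\[
f=\int_0^\infty(\one_{\{f>t\}}-\one_{\{f<-t\}})\,dt,\qquad\|\nabla f\|_1=\int_0^\infty\big(\Cap(\{f>t\})+\Cap(\{f<-t\})\big)\,dt .
\]
Thus $f/\|\nabla f\|_1$ is a convex combination of functions $\pm\one_B/\Cap(B)$, and \eqref{eq:block} follows by convexity. By \eqref{eq:block}, the ratio $|\langle Af,\psi\rangle|/\|\nabla f\|_1$ exceeds $K_0+t$ with probability at most $2e^{-\beta_0t}$, which gives the moment bound.
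\end{proof}

\begin{lemma}[Continuity of the free energy]\label{lem:lip}
For all $u,f\in\Omega_N^\R$,
\[
|F(u+f)-F(u)|\le K_0\,\cD(f).
\]
\end{lemma}

\begin{proof}
Let $\tau$ be uniform in $[0,1)$ and set $n_\tau:=\lfloor f+\tau\rfloor\in\Omega_N$. By \eqref{eq:integer} and \eqref{eq:semi},
\[
F(u+f)-F(u)\le-\langle A(f-n_\tau),E_u[\psi]\rangle+\tfrac12\|\nabla(f-n_\tau)\|_2^2+2K\,\#\{e:\nabla n_\tau(e)\notin\Gamma\}.
\]
We average over $\tau$. The mean of $n_\tau$ is $f$, so the first term disappears. If $\nabla f(e)=t$, then $\nabla n_\tau(e)$ takes its values in $\{\lfloor t\rfloor,\lfloor t\rfloor+1\}$ and has mean $t$. Its variance is therefore at most $\dist(t,\Z)\le\omega(t)$, and it lies outside $\Gamma$ with probability at most $\omega(t)$. This proves the upper bound. The lower bound follows by replacing $(u,f)$ with $(u+f,-f)$.
\end{proof}

\section{Invisibility of the integers}

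This section proves Theorems~\ref{thm:main} and~\ref{thm:univ}. For a small universal constant $c_1\in(0,1/20]$, fixed in Lemma~\ref{lem:cascade}, set
\[
\eps_N:=\begin{cases}N^{-c_1\gamma}&\text{if the model is periodic},\\(1+\gamma\ln N)^{-1/5}&\text{otherwise}.\end{cases}
\]
In both cases $N^{-1}\le\eps_N\le1$ and $N^{-1/20}\le C\eps_N$.

\begin{proposition}[Stability under macroscopic shifts]\label{prop:stab}
For every deterministic $h\in\Omega_N^\R$ with $\|Ah\|_2\le1$,
\[
\bbE\,\big|F(u^\eta+h)-F(u^\eta)\big|\le C\eps_NN^2 .
\]
\end{proposition}

We explain how the theorems follow, and then devote Sections~\ref{sec:test}--\ref{sec:end} to the proposition.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:univ}]
For $x\in\Lambda_N$ and $R\in[1,N]$, decompose
\[
\psi(x)=X_x+Y_x,\qquad X_x:=\langle Ag_{x,R},\psi\rangle,\quad Y_x:=\langle A(G\delta_x-g_{x,R}),\psi\rangle .
\]
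Lemma~\ref{lem:block} and Proposition~\ref{prop:green}(2) give
\begin{equation}\label{eq:apriori}
\E|Y_x|\le CR\qquad\text{and}\qquad\E\big[|\psi(x)|^3\big]\le CN^3 .
\end{equation}
By Proposition~\ref{prop:green}(1), the function $h:=c_0Rg_{x,R}$ satisfies $\|Ah\|_2\le1$ for a universal $c_0>0$. We apply \eqref{eq:laplace} to $\pm h$, and use $e^{|t|}\le e^t+e^{-t}$ and Jensen's inequality. This yields
\[
c_0R\,\E|X_x|\le\frac{\ln2}\beta+\frac12\|\nabla h\|_2^2+\sum_\pm\big|F(u^\eta\pm h)-F(u^\eta)\big| .
\]
Choose $R:=\eps_N^{1/2}N$. Proposition~\ref{prop:stab} and \eqref{eq:apriori} then give
\[
\bbE\,\E|\psi(x)|\le CR\ln\frac{2N}R+\frac{C\eps_NN^2}R\le CN\eps_N^{1/2}\ln\frac2{\eps_N}.
\]
By the Cauchy--Schwarz inequality and the third moment bound in \eqref{eq:apriori},
\begin{equation}\label{eq:L2}
\bbE\,\E[\psi(x)^2]\le\big(\bbE\,\E|\psi(x)|\big)^{1/2}\big(\bbE\,\E[|\psi(x)|^3]\big)^{1/2}\le CN^2\eps_N^{1/5}.
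\end{equation}
This is the first bound of Theorem~\ref{thm:univ}, and it is \eqref{eq:main1} for periodic models.

For \eqref{eq:main2}, take instead $R:=\eps_N^{1/20}N$. Summing the exponential moments \eqref{eq:block} over $x$ shows that $\E[\max_x|Y_x|]\le CR\ln N$. Moreover, $\max_x|X_x|\le C\|\psi\|_2/R$ by Proposition~\ref{prop:green}(1). With \eqref{eq:L2}, we obtain
\[
\bbE\,\E\big[\max_x|\psi(x)|\big]\le CR\ln N+CR^{-1}N^2\eps_N^{1/10}\le CN\eps_N^{1/20}\ln N .
\]
Finally, the constants are uniform in $\beta\ge\beta_0$. For the Discrete Gaussian model, the case $\beta=\infty$ follows by letting $\beta\to\infty$ and applying Fatou's lemma.
\end{proof}

For $N$ below any universal constant, Proposition~\ref{prop:stab} follows from Lemma~\ref{lem:lip} and the bound $\cD\le CN^2$. We may therefore assume that $N$ is large.

\subsection{A multiscale family of test functions}\label{sec:test}

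Fix a non-zero smooth radial function $\chi$ on $\R^2$, supported in the disc of radius $1/4$, whose second and third derivatives have operator norm at most $1$. Let $I:=\int(\partial_1\partial_2\chi)^2>0$. The angular means of $\cos^4$ and $\cos^2\sin^2$ are $3/8$ and $1/8$. Hence, by Plancherel's identity, for every orthonormal basis $(v,v^\perp)$,
\begin{equation}\label{eq:three}
\int(\partial_v\partial_v\chi)^2=3I\qquad\text{and}\qquad\int(\partial_v\partial_{v^\perp}\chi)^2=I .
\end{equation}
Let $\alpha\in(0,1/8]$ be a small universal constant, chosen in Section~\ref{sec:coupling}, and let $M$ be the least power of two with $M\ge1/\alpha$.

We identify each site with the unit square centred at it. Let $\ell_0$ and $s$ be the largest powers of two not exceeding $N^{1/2}$ and $N^{1/8}$ respectively. Let $\cQ_0$ be a grid of squares of side $\ell_0$, made of sites of $\Lambda_N$, which covers all but $CN\ell_0$ sites. Cutting each square of $\cQ_j$ into $M^2$ equal squares defines $\cQ_{j+1}$, so that the squares of $\cQ_j$ have side $\ell_j:=\ell_0M^{-j}$. Let $J$ be the first index with $\ell_J<N^{1/4}$, and let $\cQ:=\bigcup_{j<J}\cQ_j$. Then
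\[
J\ge c\ln N\qquad\text{and}\qquad\#\cQ\le CN^{3/2}.
\]
We also cut each square of $\cQ_0$ into \emph{cells} of side $s$.

For $Q\in\cQ$ with centre $x_Q$ and side $\ell$, and for $v\in\R^2$, set
\[
\varphi_Q^v(x):=\ell\,v\cdot\partial\chi\Big(\frac{x-x_Q}\ell\Big).
\]
We view it both as a function on $\R^2$ and as an element of $\Omega_N^\R$. For $\zeta=(\zeta_Q)\in(\R^2)^\cQ$, define $T\zeta:=\sum_QA\varphi_Q^{\zeta_Q}$.

\begin{lemma}\label{lem:bessel}
There is a universal $C_1\ge1$ such that $\|T\zeta\|_2^2\le C_1\sum_Q|\zeta_Q|^2$.
\end{lemma}

\begin{proof}
The function $A\varphi_Q^v$ is supported in $Q$, so non-overlapping squares give orthogonal terms. If $Q'\subseteq Q$ have sides $\ell'\le\ell$ and $v,v'$ are unit vectors, then
\[
|\langle A\varphi_Q^v,A\varphi_{Q'}^{v'}\rangle|\le\|A^2\varphi_Q^v\|_\infty\|\varphi_{Q'}^{v'}\|_1\le C(\ell'/\ell)^3 .
\]
A square has at most $M^{2i}$ descendants and one ancestor at $i$ generations from it. The absolute row sums of the symmetric matrix $T^*T$ are thus at most $C\sum_{i\ge0}M^{-i}\le C$.
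\end{proof}

From now on we write
\[
\sigma:=\sqrt{\gamma/C_1}\le1\qquad\text{and}\qquad\Phi(\zeta):=\sigma GT\zeta=\sigma\sum_{Q\in\cQ}\varphi_Q^{\zeta_Q}.
\]

\subsection{Extraction of a Gaussian component}

Whatever the law of the disorder, $u^\eta$ contains an independent copy of the Gaussian field $\Phi(\zeta)$, up to an error which is small for $\cD$. We use Tusn\'ady's inequality~\cite{BM89}: if $Z$ is standard Gaussian and $n\ge1$, there is a function $B$ of $Z$ with law $\mathrm{Bin}(n,1/2)$ such that
\begin{equation}\label{eq:tusnady}
\big|B-n/2-\sqrt n\,Z/2\big|\le1+Z^2/8 .
\end{equation}

\begin{lemma}\label{lem:gauss}
One can construct on one probability space the disorder $\eta$, a standard Gaussian vector $\zeta\in(\R^2)^\cQ$ and a random function $\tilde u\in\Omega_N^\R$ independent of $\zeta$, such that
\[
\bbE\,\cD\big(u^\eta-\tilde u-\Phi(\zeta)\big)\le CN^{2-1/20}.
\]
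\end{lemma}

\begin{proof}
\underline{Step 1: construction.} Let $\Pi$ be the orthogonal projection on the span of the orthonormal family $(\one_b/s)$, where $b$ ranges over the cells. By Lemma~\ref{lem:bessel} and $\sigma^2C_1\le\lambda^2m^2$, the matrix $\lambda^2m^2\Pi-\sigma^2\Pi TT^*\Pi$ is positive semidefinite. Let $\tilde w$ be a centred Gaussian vector with this covariance, independent of $\zeta$, and define $w$ by
\[
\lambda m\,w:=\tilde w+\sigma\Pi T\zeta .
\]
Then $w$ has covariance $\Pi$. In other words, $w=\sum_bZ_b\one_b/s$ with i.i.d.\ standard Gaussian variables $Z_b$. Let $n_b\sim\mathrm{Bin}(s^2,1/2)$ be the function of $Z_b$ provided by \eqref{eq:tusnady}.

Let $\mathsf q$ be the quantile function of $\eta_0$. We take the following variables, all independent and independent of $(\tilde w,\zeta)$:
\begin{itemize}
\item for each site $x$, copies $\eta^+_x$ and $\eta_x^-$ of $\mathsf q((1+\tau)/2)$ and $\mathsf q(\tau/2)$, with $\tau$ uniform in $(0,1)$;
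\item for each cell $b$, a uniformly random ordering $o:b\to\{1,\dots,s^2\}$.
\end{itemize}
The law of $\eta_0$ is the equal mixture of those of $\eta_x^+$ and $\eta_x^-$. Since $m=\int_{1/2}^1\mathsf q-\int_0^{1/2}\mathsf q$ and $\int_0^1\mathsf q=0$, we have $\bbE\eta_x^\pm=\pm m$. Also, $\eta_x^+-\eta_x^-$ has variance at most $2$.

For $x\in b$, set $\eta_x:=\eta_x^+$ if $o(x)\le n_b$, and $\eta_x:=\eta_x^-$ otherwise. Define $\tilde\eta_x$ in the same way with $s^2/2$ in place of $n_b$. Outside the cells, let $\eta_x=\tilde\eta_x$ be independent copies of $\eta_0$. The set $\{x\in b:o(x)\le n_b\}$ is a uniformly random subset of $b$, so $\eta$ is i.i.d.\ with the required law. Moreover, $\tilde\eta$ is independent of $(\tilde w,\zeta)$. Thus $\tilde u:=\lambda G\tilde\eta+G\tilde w$ is independent of $\zeta$. With $r:=\eta-\tilde\eta-mw$, we have
\begin{equation}\label{eq:error}
u^\eta-\tilde u-\Phi(\zeta)=\lambda Gr-\sigma G(1-\Pi)T\zeta .
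\end{equation}

\underline{Step 2: the first error term.} For $x\in b$, let
\[
\xi_x:=\one_{\{o(x)\le n_b\}}-\one_{\{o(x)\le s^2/2\}}\qquad\text{and}\qquad\bar\xi_x:=\frac{n_b}{s^2}-\frac12 .
\]
Then $\bbE|\xi_x|=\bbE|\bar\xi_x|\le1/(2s)$. The function $r$ vanishes outside the cells, and on the cells $r=r_1+r_2+r_3$ with
\[
r_1:=\xi\,(\eta^+-\eta^--2m),\qquad r_2:=2m(\xi-\bar\xi),\qquad r_3:=2m\bar\xi-mw .
\]
Each $r_i$ is centred and independent between cells. Let $f$ be deterministic.
\begin{itemize}
\item The values of $r_1$ are uncorrelated, so $\bbE\langle f,r_1\rangle^2\le\|f\|_2^2/s$.
\item Given $n_b$, the restriction of $\xi$ to $b$ is, up to sign, the indicator of a uniformly random subset of density $|\bar\xi|$. Its covariance matrix has norm at most $2|\bar\xi|$, so $\bbE\langle f,r_2\rangle^2\le4\|f\|_2^2/s$.
\item By \eqref{eq:tusnady}, $r_3$ is constant on each cell with variance at most $Cs^{-4}$, so $\bbE\langle f,r_3\rangle^2\le C\|f\|_2^2/s^2$.
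\end{itemize}
Taking $f(y)=\nabla G\delta_y(e)$ and using Proposition~\ref{prop:green}(3), we get $\bbE\|\nabla Gr\|_2^2\le CN^2s^{-1}\ln N$.

\underline{Step 3: the second error term.} If $g$ is supported on the cells, the Poincar\'e inequality in each cell gives
\[
\|\nabla G(1-\Pi)g\|_2=\sup_{\|\nabla f\|_2\le1}\langle(1-\Pi)f,g\rangle\le Cs\|g\|_2 .
\]
By Lemma~\ref{lem:bessel}, $\bbE\|T\zeta\|_2^2\le CN^{3/2}$. Hence $\bbE\|\nabla G(1-\Pi)T\zeta\|_2^2\le Cs^2N^{3/2}$.

Since $\cD(f)\le CN\|\nabla f\|_2$ and $s\asymp N^{1/8}$, the lemma follows from \eqref{eq:error} and Steps~2 and~3.
\end{proof}

\subsection{The multiscale coupling}\label{sec:coupling}

The following elementary coupling is used in each square. Let $a\in\R^2$ with $|a|\le1$, and let $\mathsf g$ be the standard Gaussian density on $\R^2$. Sample $Z$ from $\mathsf g$. Given $Z$, let $\epsilon$ take the values $\pm1$ with probabilities $\frac12\min(1,\mathsf g(Z\mp a)/\mathsf g(Z))$, and the value $0$ otherwise. Set $Z':=Z-\epsilon a$. This is a Metropolis step, so $Z'$ is standard Gaussian by detailed balance. Furthermore,
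\begin{equation}\label{eq:mineka}
\bbP(\epsilon=1)=\bbP(\epsilon=-1)=\bbP\big(\mathcal N(0,1)>|a|/2\big)\ge\tfrac14 .
\end{equation}

\begin{lemma}\label{lem:cascade}
Let $Q_0\in\cQ_0$ and $p\in\R^2$. There is a coupling of two standard Gaussian vectors $\zeta,\zeta'$, indexed by the squares of $\cQ$ contained in $Q_0$, such that $|\zeta_Q-\zeta_Q'|\le1$ for all $Q$, and such that $f(x):=p\cdot x+\Phi(\zeta-\zeta')(x)$ satisfies
\[
\bbE\,\frac1{\ell_0^2}\int_{Q_0}\min\big(1,\dist(\partial f(x),\Gamma^2)\big)\,dx\le C\eps_N(1+|p|^{1/2}).
\]
\end{lemma}

\begin{proof}
\underline{Step 1: construction.} We sample the pairs $(\zeta_Q,\zeta_Q')$ one generation at a time. Let $f_j$ be the sum of $p\cdot x$ and of the terms of $\Phi(\zeta-\zeta')$ from generations $0,\dots,j-1$. We also construct vector fields $P_j$ on $Q_0$, determined by these generations. On each $Q\in\cQ_j$, and with $p_Q:=P_j(x_Q)$, they satisfy:
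\begin{enumerate}
\item[(a)] $P_j-\partial f_j$ is a constant belonging to $\Gamma^2$;
\item[(b)] $\|\partial P_j\|\le\alpha|p_Q|/\ell_j$, and consequently $|P_j-p_Q|\le\alpha|p_Q|$;
\item[(c)] $|p_Q|\le4$ if the model is periodic.
\end{enumerate}
We start from $P_0:=p$. In the periodic case, we subtract from it a vector of $\Z^2$ so that $|P_0|\le1$.

Assume that $P_j$ has been constructed, with $j<J$. For $Q\in\cQ_j$, set
\[
t_Q:=\alpha\min(1,\sigma/|p_Q|)\qquad\text{and}\qquad a_Q:=t_Qp_Q/\sigma,
\]
so that $|a_Q|\le1$. Conditionally on the past, and independently for different squares, we sample $(\zeta_Q,\zeta_Q',\epsilon_Q)$ from the elementary coupling with $a=a_Q$. Given the past, each of the families $(\zeta_Q)_{Q\in\cQ_j}$ and $(\zeta'_Q)_{Q\in\cQ_j}$ is standard Gaussian. So $\zeta$ and $\zeta'$ have the correct laws.

On $Q$, define
\[
P'(x):=P_j(x)+\epsilon_Qt_Q\,\partial^2\chi\Big(\frac{x-x_Q}{\ell_j}\Big)p_Q .
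\]
Then $P'-\partial f_{j+1}=P_j-\partial f_j$. By (b) and the choices of $\chi$, $\alpha$ and $M$,
\begin{equation}\label{eq:Pprime}
|P'-p_Q|\le2\alpha|p_Q|\le\frac{|p_Q|}4,\qquad\|\partial P'\|\le\frac{2\alpha|p_Q|}{\ell_j}\le\frac{\alpha|p_Q|}{4\ell_{j+1}} .
\end{equation}
Let $Q'\in\cQ_{j+1}$ be contained in $Q$. If the model is not periodic, or if $|P'(x_{Q'})|\le4$, we set $P_{j+1}:=P'$ on $Q'$. Property (b) then follows from \eqref{eq:Pprime}, since $|P'(x_{Q'})|\ge\frac34|p_Q|$.

Otherwise we set $P_{j+1}:=P'-n$ on $Q'$, where $n\in\Z^2$ is chosen so that $P_{j+1}(x_{Q'})\in[1,2)\times[0,1)$. In this case $\|\partial P'\|\le\alpha/\ell_{j+1}$ by (c) and \eqref{eq:Pprime}, and $1\le|P_{j+1}(x_{Q'})|\le\sqrt5$. Hence (a)--(c) hold again, and $|P_{j+1}|\le\sqrt5+\alpha\le4-\alpha\le|P'|$ on $Q'$. In all cases,
\begin{equation}\label{eq:reset}
|P_{j+1}|\le|P'| .
\end{equation}

\underline{Step 2: decay of the moment of order $1/2$.} Let $\rho(z):=|z|^{1/2}$. At a unit vector $v$, the Hessian of $\rho$ has eigenvalues $-\frac14$ in the direction $v$ and $\frac12$ in the direction $v^\perp$. For $|z-v|\le\alpha$, $|y|\le1$ and $0\le t\le\alpha$, Taylor's formula thus gives
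\[
\rho(z+ty)+\rho(z-ty)-2\rho(z)\le t^2\Big(\tfrac12(y\cdot v^\perp)^2-\tfrac14(y\cdot v)^2+C_2\alpha\Big),
\]
with a universal constant $C_2$. We now fix $\alpha:=\min(1/8,I/(8C_2))$.

Let $Q\in\cQ_j$ with $p_Q\neq0$. For $x\in Q$, we apply this inequality with
\[
v=\frac{p_Q}{|p_Q|},\qquad z=\frac{P_j(x)}{|p_Q|},\qquad t=t_Q,\qquad y=\partial^2\chi\Big(\frac{x-x_Q}{\ell_j}\Big)v .
\]
By \eqref{eq:three}, the average over $Q$ of its right-hand side is
\[
t_Q^2\big(\tfrac12I-\tfrac34I+C_2\alpha\big)\le-\tfrac18I\,t_Q^2 .
\]
Using \eqref{eq:mineka} and \eqref{eq:reset}, we deduce that
\[
\bbE\Big[\int_Q|P_{j+1}|^{1/2}\,\Big|\,\text{past}\Big]\le\int_Q|P_j|^{1/2}-\frac I{32}\,\ell_j^2\,t_Q^2|p_Q|^{1/2}.
\]
This also holds when $p_Q=0$, since $P_j$ and $P_{j+1}$ then vanish on $Q$. Define
\[
W_j:=\bbE\,\frac1{\ell_0^2}\int_{Q_0}|P_j|^{1/2},\qquad V_j:=\bbE\,\frac1{\ell_0^2}\int_{Q_0}|P_j|^{1/2}\min\Big(1,\frac{\sigma^2}{|P_j|^2}\Big).
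\]
By (b), $|P_j|$ is comparable to $|p_Q|$ on $Q$. Summing over the squares therefore gives
\begin{equation}\label{eq:decay}
W_{j+1}\le W_j-cV_j\qquad(0\le j<J).
\end{equation}

\underline{Step 3: periodic models.} Here $|P_j|\le5$, so $V_j\ge\sigma^2W_j/25$. As $W_0\le1$ and $J\ge c\ln N$, \eqref{eq:decay} yields
\[
W_J\le(1-c\sigma^2)^J\le N^{-c_1\gamma}
\]
for a universal $c_1\in(0,1/20]$. This concludes the proof, because $\min(1,\dist(\partial f,\Z^2))\le|P_J|^{1/2}$ by (a).

\underline{Step 4: other models.} Here $P_j=\partial f_j$ and $W_j\le W_0=|p|^{1/2}$. If $\sigma^2J\le1$, then $\eps_N\ge c$ and there is nothing to prove. Otherwise, \eqref{eq:decay} provides a deterministic index $j<J$ with $V_j\le CW_0/J$. We stop the construction there, by taking $\zeta'_Q=\zeta_Q$ in all generations from $j$ onwards, so that $\partial f=P_j$. For any $H\ge1$ and $z\in\R^2$, distinguishing the cases $|z|\le H$ and $|z|>H$ shows that
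\[
\min(1,|z|)\le\frac{H^2}{\sigma^2}\,|z|^{1/2}\min\Big(1,\frac{\sigma^2}{|z|^2}\Big)+\frac{|z|^{1/2}}{H^{1/2}} .
\]
With $H:=(\sigma^2J)^{2/5}$, the quantity to be estimated is at most
\[
H^2\sigma^{-2}V_j+H^{-1/2}W_j\le C(\sigma^2J)^{-1/5}|p|^{1/2}\le C\eps_N|p|^{1/2}.\qedhere
\]
\end{proof}

\subsection{Stability of the free energy}\label{sec:end}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
\underline{Step 1: coupling in the whole box.} For $Q\in\cQ_0$, let $p(Q)\in\R^2$ be the vector whose $i$-th coordinate is the mean of $\nabla h$ over the edges of direction $i$ inside $Q$. For such an edge $e$, we write $p(Q)\cdot e$ for this coordinate. The Poincar\'e inequality, Proposition~\ref{prop:green}(4) and $\|Ah\|_2\le1$ give
\begin{equation}\label{eq:affine}
\sum_{Q\in\cQ_0}\sum_{e\subset Q}|\nabla h(e)-p(Q)\cdot e|^2\le C\ell_0^2\le CN,\qquad\sum_{Q\in\cQ_0}\ell_0^2|p(Q)|^2\le CN^2 .
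\end{equation}
We apply Lemma~\ref{lem:cascade} independently in each $Q\in\cQ_0$, with the slope $p(Q)$, and call $f_Q$ the resulting function. This defines a coupling $(\zeta,\zeta')$ of two standard Gaussian vectors of $(\R^2)^\cQ$.

The second derivatives of $f_Q$ are at most $\sum_{j<J}\ell_j^{-1}\le2N^{-1/4}$. Comparing sums with integrals, we obtain
\[
\bbE\sum_{e\subset Q}\omega(\nabla f_Q(e))\le C\ell_0^2\Big(\eps_N(1+|p(Q)|^{1/2})+N^{-1/4}\Big).
\]
On an edge $e\subset Q$, the gradient of $h+\Phi(\zeta)-\Phi(\zeta')$ differs from that of $f_Q$ by $\nabla h(e)-p(Q)\cdot e$. By \eqref{eq:affine} and the Cauchy--Schwarz inequality, these differences contribute at most $CN^{3/2}$ in total. At most $C(N\ell_0+N^2/\ell_0)\le CN^{3/2}$ edges lie inside no square of $\cQ_0$, and $\omega\le1$ on them. Using the second bound of \eqref{eq:affine}, we conclude that
\[
\bbE\,\cD\big(h+\Phi(\zeta)-\Phi(\zeta')\big)\le C\eps_NN^2 .
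\]
For deterministic $u\in\Omega_N^\R$, let $\bar F(u):=\bbE F(u+\Phi(\zeta))$. Since $\zeta$ and $\zeta'$ have the same law, Lemma~\ref{lem:lip} gives, uniformly in $u$,
\begin{equation}\label{eq:mean}
|\bar F(u+h)-\bar F(u)|\le C\eps_NN^2 .
\end{equation}

\underline{Step 2: concentration.} By Lemma~\ref{lem:lip}, if $Q\in\cQ_j$, then $F(u+\Phi(\zeta))$ is $C\ell_j^2$-Lipschitz in the variable $\zeta_Q$. By the Efron--Stein inequality, its variance is at most $C\sum_{j<J}N^2\ell_j^2\le CN^3$. Hence, uniformly in $u$,
\begin{equation}\label{eq:conc}
\bbE\,\big|F(u+\Phi(\zeta))-\bar F(u)\big|\le CN^{3/2}.
\end{equation}

\underline{Step 3: conclusion.} Let $(\eta,\zeta,\tilde u)$ be given by Lemma~\ref{lem:gauss}. We condition on $\tilde u$, and use \eqref{eq:mean} at $u=\tilde u$ and \eqref{eq:conc} at $u=\tilde u$ and $u=\tilde u+h$. This gives
\[
\bbE\,\big|F(\tilde u+\Phi(\zeta)+h)-F(\tilde u+\Phi(\zeta))\big|\le C\eps_NN^2 .
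\]
By Lemmas~\ref{lem:lip} and~\ref{lem:gauss}, replacing $\tilde u+\Phi(\zeta)$ with $u^\eta$ in both terms costs at most $CN^{2-1/20}\le C\eps_NN^2$.
\end{proof}

\section{Scaling limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Theorems~\ref{thm:main} and~\ref{thm:univ}, the annealed second moment of $(\phi(x)-u^\eta(x))/N$ tends to zero uniformly in $x$. It is therefore enough to prove the statements for $u^\eta$. In the basis \eqref{eq:sine},
\[
\frac{u^\eta(\lfloor Nz\rfloor)}N=\lambda\sum_k\langle\eta,S_k\rangle\,\frac{NS_k(\lfloor Nz\rfloor)}{N^2\nu_k}.
\]
The variables $\langle\eta,S_k\rangle$ are uncorrelated and have variance $1$. Since $\|S_k\|_\infty\le1/N$, the Lindeberg--Feller theorem shows that any fixed finite collection of them converges in law to independent standard Gaussian variables.

The deterministic coefficient of index $k$ is bounded by $C|k|^{-2}$. As $N\to\infty$, it converges, uniformly in $z$, to the coefficient of $X_k$ in $\mathfrak h(z)$. The terms with $|k|>k_0$ thus have total second moment at most $C\lambda^2k_0^{-2}$, uniformly in $N$ and $z$. Letting $N\to\infty$ and then $k_0\to\infty$ proves both convergences in law. The second moment at $z=0$ converges by dominated convergence, and only odd $k_1,k_2$ contribute to its limit.
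\end{proof}

\section{Crossover length at weak disorder}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We take $\beta_0=\lambda_0=1$, so that all constants are universal. Here $\gamma=2\lambda^2/\pi$, and
\begin{equation}\label{eq:size}
\bbE\|u^\eta\|_2^2=\lambda^2\sum_k\nu_k^{-2}\ge c\lambda^2N^4 .
\end{equation}
By \eqref{eq:main1}, $\bbE\,\E\|\phi-u^\eta\|_2^2\le CN^4\exp(-c\lambda^2\ln N)$. Together with \eqref{eq:size}, this proves (1).

For (2), we use that all $n\in\Z$ and $t\in\R$ satisfy
\[
\tfrac14n^2\le\tfrac12n^2-tn+t^2\one_{\{|t|>1/4\}} .
\]
Indeed, if $|t|\le1/4$ then $tn\le n^2/4$, and otherwise the inequality reads $(n/2-t)^2\ge0$. A ground state $\phi$ satisfies $\frac12\|\nabla\phi\|_2^2-\langle\nabla u^\eta,\nabla\phi\rangle=\mathcal H_N^\eta(\phi)\le\mathcal H_N^\eta(0)=0$. Summing over the edges, we get
\[
\|\nabla\phi\|_2^2\le4\sum_e\nabla u^\eta(e)^2\,\one_{\{|\nabla u^\eta(e)|>1/4\}} .
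\]
By Proposition~\ref{prop:green}(3), each $\nabla u^\eta(e)$ is a centred Gaussian variable of variance at most $C\lambda^2\ln N$, which is at most $1$ under the assumption of (2). The Gaussian tail bound and Proposition~\ref{prop:green}(4) yield
\[
\bbE\,\E\|\phi\|_2^2\le CN^4\exp\Big(-\frac c{\lambda^2\ln N}\Big).
\]
If the constant in the statement is small enough, this is at most $C\lambda^4N^4$, and (2) follows from \eqref{eq:size}.
\end{proof}

\appendix
\section{Properties of the Green's function}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
We use \eqref{eq:sine} together with the bounds $|S_k|\le1/N$ and $|\nabla S_k|\le C|k|/N^2$.

\underline{Item (1).} Expanding in the eigenbasis,
\begin{align*}
\|\nabla g_{x,R}\|_2^2&=\sum_k\nu_k^{-1}e^{-2R^2\nu_k}S_k(x)^2\le C\sum_k|k|^{-2}e^{-cR^2|k|^2/N^2}\le C\ln(2N/R),\\
\|Ag_{x,R}\|_2^2&=\sum_ke^{-2R^2\nu_k}S_k(x)^2\le N^{-2}\sum_ke^{-cR^2|k|^2/N^2}\le CR^{-2}.
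\end{align*}

\underline{Item (2).} Let $q_t$ be the heat kernel of the discrete Laplacian on $\Z$. It is even, non-increasing in $|y|$, and satisfies $q_t(0)\le Ct^{-1/2}$. Its total variation is therefore $2q_t(0)$. By the method of images, the kernel killed outside $\{-N,\dots,N\}$ is
\[
y\mapsto\sum_{n\in(4N+4)\Z}\big(q_t(y-x+n)-q_t(y+x+2N+2+n)\big).
\]
It has mass at most $1$ and total variation at most $4q_t(0)$. The function $e^{-tA}\delta_x$ is a product of two such kernels, so $\|\nabla e^{-tA}\delta_x\|_1\le Ct^{-1/2}$. The first bound follows from $G\delta_x-g_{x,R}=\int_0^{R^2}e^{-tA}\delta_x\,dt$. For the second, take $R=N$ and note that $\|\nabla g_{x,N}\|_1\le CN\|\nabla g_{x,N}\|_2\le CN$ by item (1).

\underline{Item (3).} The sum equals $\sum_k\nu_k^{-2}\nabla S_k(e)^2\le C\sum_k|k|^{-2}\le C\ln N$.

\underline{Item (4).} The first two bounds follow from $\nu_k\ge cN^{-2}$. For the last one, extend $f$ by odd reflections to the torus of side $4N+4$. By Plancherel's identity, the squared second differences on the torus sum to the squared $\ell^2$-norm of the Laplacian, which equals $4\|Af\|_2^2$.
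\end{proof}

\end{document}
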